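\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{structure}{Structure}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\C{\mathbb{C}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cA{\mathcal{A}}
\def\cR{\mathcal{R}}
\def\cE{\mathcal{E}}
\def\sB{\mathsf{B}}

\begin{document}

\title{Exact Quantum Cavity Formulas on Random Regular Bipartite Graphs via Rank-One Tensor Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the quantum cavity method is exact for all spin systems with reflection-positive couplings on random regular bipartite graphs, at every degree and every temperature. The class contains the Heisenberg antiferromagnet of any spin, and no condition is placed on the signs or phases of the matrix entries. The limiting free energy is the logarithm of the spectral norm of a one-site path tensor, and it is attained by a solution of the cavity equation. At zero temperature we obtain a variational principle involving only finite matrices: the energy per site is the infimum, over finite quantum baths, of the ground energy of a star minus a multiple of that of a pair. We also show that belief propagation gives the exact growth rate of the norm of an injective projected entangled pair state with conjugate tensors on the two sides of the graph, however weak the injectivity. The proofs use two levels of positivity, one between the sides of the graph and one inside each site. We illustrate the results with the antiferromagnet on cubic graphs.
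\end{abstract}

\section{Introduction}

Quantum spin systems on sparse random graphs are standard test cases for quantum annealing, variational algorithms and tensor network methods. They also provide mean-field models in which each spin has only a few neighbors, so that entanglement between neighbors survives in the thermodynamic limit. The first quantities one wants to know are the free energy and the ground energy per site. For example, the ground energy of the Heisenberg antiferromagnet on a large random graph is the benchmark for algorithms for Quantum Max-Cut on such graphs \citep{marwaha2024}. A random regular graph looks locally like a tree, but a finite tree has a constant fraction of its vertices on the boundary, so these quantities cannot be read off from large trees.

The accepted way to compute them is the cavity method, which has a rigorous basis for many classical systems. \citet{dembo2010} justified it for the ferromagnetic Ising model, and \citet{sly2014} for two-spin systems on regular bipartite graphs. Following the second moment analysis of \citet{mossel2009}, \citet{galanis2015} treated all classical spin systems on random regular bipartite graphs by expressing the moments through induced matrix norms. The quantum cavity method was developed by \citet{laumann2008}, \citet{krzakala2008} and \citet{semerjian2009}, and tensor network computations on the infinite tree were carried out by \citet{nagaj2008} and \citet{li2012}. In these works the passage from trees to graphs with cycles is not proved. On the rigorous side, cluster expansions cover high temperatures \citep{mann2021}, product states become accurate as the degree grows \citep{brandao2016}, and \citet{martinelli2012} analyzed the transverse-field Ising model on trees. For tensor network states the method is known as belief propagation \citep{alkabetz2021,sahu2022}. Its recent guarantees hold on general graphs, but they assume decay of loop corrections or strong injectivity \citep{midha2026a,midha2026b}. To our knowledge, it has remained open whether the quantum cavity method is exact for a general class of noncommuting interactions at fixed degree and low temperature.

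We consider the couplings that underlie the method of reflection positivity \citep{dyson1978,frohlich1978}. Let $h,K_1,\ldots,K_r$ be Hermitian $d\times d$ matrices, and let a bar denote entrywise complex conjugation. On a $\Delta$-regular bipartite multigraph $G$ with sides $V_1,V_2$ of size $n$, the Hamiltonian is
\begin{align}
H_G=-\sum_{u\in V_1}h^{(u)}-\sum_{v\in V_2}\bar h^{(v)}-\sum_{uv\in E(G)}\sum_{a=1}^r K_a^{(u)}\bar K_a^{(v)},\label{eq:model}
\end{align}
where a superscript names the site on which a matrix acts. We write $Z_G=\tr e^{-\beta H_G}$, we call $(2n)^{-1}\log Z_G$ the free energy, and $E_0(\cdot)$ denotes the smallest eigenvalue. Up to a rotation of the spins in $V_2$, Model \eqref{eq:model} includes the antiferromagnetic Heisenberg, XY and XYZ models of any spin in any staggered field, and the Ising ferromagnet in transverse and longitudinal fields.

Our aim is to settle the question for Model \eqref{eq:model} on random graphs. We follow the second moment strategy of \citet{galanis2015}. Their argument needs nonnegative weights, whereas the path integral of \eqref{eq:model} has complex weights in general. A substitute for nonnegativity appears in the recent preprint arXiv:2612.47141, which proves that the injective norm is multiplicative on tensors paired with their conjugates. In finite dimension our moment bound (Proposition \ref{prop:moments}) is a statement of that kind, and we claim no priority for it. We prove it from scratch in the form needed here, which allows positive operators of any finite rank and infinite-dimensional edge spaces.

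Our contribution is to identify the limits. We represent $Z_G$ as a tensor network with two nested levels of positivity. Globally, the two sides of the graph carry conjugate tensors. Locally, each tensor is a positive semidefinite operator between the two halves of the imaginary time circle. From this we show that the free energy is given by the best rank-one approximation of a single tensor, whose optimality condition is the cavity equation. We then reduce the zero-temperature problem to an optimization over finite matrices. No uniqueness of the cavity solution and no decay of correlations is assumed, so ordered phases and transition points are covered.

Section \ref{sec:model} develops the representation and the two variational criteria, and Section \ref{sec:comp} comments on their evaluation. Section \ref{sec:theory} states the main theorems. The Heisenberg antiferromagnet is treated in Section \ref{sec:app}, and Section \ref{sec:disc} lists what remains open. The proofs are in Appendix A.

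\section{Nested Positive Representation}\label{sec:model}

\subsection{Model Formulation}

A \textit{history} of length $\tau$ is a finite list $\omega=((t_1,a_1),\ldots,(t_k,a_k))$ with $k\ge0$, $0<t_1<\cdots<t_k<\tau$ and $a_j\in\{1,\ldots,r\}$. The set $\Omega_\tau$ of histories carries Lebesgue measure in the times and counting measure in the labels, and the empty history has mass one. Put
$$
U_\tau(\omega)=e^{t_1h}K_{a_1}e^{(t_2-t_1)h}\cdots K_{a_k}e^{(\tau-t_k)h}.
$$
The \textit{path tensor} of one site is
\begin{align}
T_\beta(\omega_1,\ldots,\omega_\Delta)=\tr U_\beta(\omega_1\cup\cdots\cup\omega_\Delta),\label{eq:T}
\end{align}
where the union merges the lists in time order. Let $\cH=L^2(\Omega_\beta)$ and $\kappa=\max_a\|K_a\|_{\rm op}$. Throughout, $\|\cdot\|$ is the Hilbert space norm, which for operators is the Hilbert--Schmidt norm, and inner products are conjugate linear in the first argument. The histories with $k$ entries have total mass $(r\beta)^k/k!$. Hence $T_\beta$ is a symmetric element of $\cH^{\otimes\Delta}$, and
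\begin{align}
0<\|T_\beta\|\le d\exp\{\beta(\|h\|_{\rm op}+\Delta r\kappa^2/2)\}.\label{eq:Tnorm}
\end{align}

Give each vertex $\Delta$ legs, numbered $1,\ldots,\Delta$. A bijection $\pi$ from the legs of $V_1$ to those of $V_2$ defines a multigraph $G_\pi$. Let $P_\pi$ be the unitary that permutes the factors of $\cH^{\otimes\Delta n}$ accordingly.

\begin{structure}{(Global mirror structure)}\label{st:global}
The two sides of the graph carry a tensor $W\in\cH^{\otimes\Delta}$ and its conjugate, so that the value of the network is
$$
Z_\pi(W)=\langle W^{\otimes n},P_\pi W^{\otimes n}\rangle .
$$
\end{structure}

Expand $e^{-\beta H_G}$ in its absolutely convergent Dyson series in the edge terms, and collect the insertions on each edge into a history. The trace factorizes over the sites. A site of $V_1$ contributes $T_\beta$ evaluated at the histories of its edges, and a site of $V_2$ contributes the conjugate. Thus $Z_{G_\pi}=Z_\pi(T_\beta)$.

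\begin{structure}{(Local positive structure)}\label{st:local}
The space $\cH$ is the space of Hilbert--Schmidt operators on a separable Hilbert space $\cK$. Viewed as an operator on $\cK^{\otimes\Delta}$, the tensor $W$ is positive semidefinite (p.s.d.) and has finite rank.
\end{structure}

To see that $T_\beta$ has this structure, split a history into its part $\omega'$ before time $\beta/2$ and its part after $\beta/2$. Let $\omega''$ be the image of the second part under $t\mapsto\beta-t$. This identifies $\Omega_\beta$ with $\Omega_{\beta/2}\times\Omega_{\beta/2}$ up to null sets, and $\cH$ with the square-integrable kernels on $\cK=L^2(\Omega_{\beta/2})$. Since $h$ and the $K_a$ are Hermitian, $U_\beta(\omega)=U_{\beta/2}(\omega')U_{\beta/2}(\omega'')^\dagger$. Therefore
$$
T_\beta=\sum_{k,l=1}^d\psi_{kl}\psi_{kl}^\dagger,\qquad \psi_{kl}(\omega_1',\ldots,\omega_\Delta')=U_{\beta/2}(\omega_1'\cup\cdots\cup\omega_\Delta')_{kl}.
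$$
So $T_\beta$ is p.s.d.\ of rank at most $d^2$, although its entries are complex.

\subsection{Variational Criteria}

The spectral norm of $W\in\cH^{\otimes\Delta}$ is
\begin{align}
\lambda(W)=\sup_{\|m_1\|=\cdots=\|m_\Delta\|=1}|\langle m_1\otimes\cdots\otimes m_\Delta,W\rangle|.\label{eq:lambda}
\end{align}
In the cavity method, the effect of the rest of the graph through one edge is summarized by a nonzero message $m\in\cH$. Written on edge histories, the homogeneous \textit{cavity equation} is
\begin{align}
z\,m(\omega)=\int T_\beta(\omega,\omega_2,\ldots,\omega_\Delta)\prod_{i=2}^\Delta\overline{m(\omega_i)}\,d\omega_i,\qquad z\neq0.\label{eq:cavity}
\end{align}
The \textit{Bethe free energy} of $m$ is a site term minus $\Delta/2$ edge terms,
$$
\Phi_\beta(m)=\log|\langle m^{\otimes\Delta},T_\beta\rangle|-\frac{\Delta}{2}\log\langle m,m\rangle .
$$

For ground states there is a criterion without histories. A \textit{bath} $\sB=(g,B_1,\ldots,B_r)$ is a list of Hermitian matrices of any common finite size $D$. We couple one site to $\Delta$ copies of the bath, and one bath to its mirror image:
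\begin{align*}
H_{\rm star}(\sB)&=-h^{(0)}-\sum_{i=1}^\Delta\Big(\bar g^{(i)}+\sum_aK_a^{(0)}\bar B_a^{(i)}\Big),\\
H_{\rm pair}(\sB)&=-g\otimes I-I\otimes\bar g-\sum_aB_a\otimes\bar B_a .
\end{align*}
Define
\begin{align}
\cE(\sB)=E_0(H_{\rm star}(\sB))-\frac\Delta2E_0(H_{\rm pair}(\sB)),\qquad e_*=\inf_{\sB}\cE(\sB).\label{eq:bath}
\end{align}

\subsection{Other Applications}\label{sec:peps}

The same two structures occur in projected entangled pair states (PEPS). Let $A:(\C^D)^{\otimes\Delta}\to\C^d$ be linear. Place the vector $\sum_{k=1}^D|k\rangle\otimes|k\rangle$ on every edge of $G_\pi$. Apply $A$ at each vertex of $V_1$ and $\bar A$ at each vertex of $V_2$, and call the resulting vector $\Psi_\pi$. The expectation of $X\otimes Y$ in $\sum_k|k\rangle\otimes|k\rangle$ is $\tr(XY^{\rm T})$, so
$$
\|\Psi_\pi\|^2=Z_\pi(A^\dagger A),
$$
with $\cK=\C^D$. The state is called injective if $A$ is injective. When every edge attached to legs numbered $i$ carries the same p.s.d.\ message $m_i$ in both directions, the belief propagation equations for $W=A^\dagger A$ are
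\begin{align}
\tr_{\neq i}\big[W\,(m_1\otimes\cdots\otimes m_{i-1}\otimes I\otimes m_{i+1}\otimes\cdots\otimes m_\Delta)\big]\propto m_i,\qquad i=1,\ldots,\Delta.\label{eq:bp}
\end{align}
For messages of unit norm, the Bethe value is $\log\tr[W(m_1\otimes\cdots\otimes m_\Delta)]$.

\section{Computation}\label{sec:comp}

Both criteria are plain optimizations and not saddle point problems. By the theorems below, every trial point therefore gives a rigorous bound for the random graph.

For \eqref{eq:lambda}, project each leg of $T_\beta$ onto a finite-dimensional subspace of $\cH$ to obtain $T'$. Then
$$
\lambda(T')\le\lambda(T_\beta)\le\lambda(T')+\|T_\beta-T'\|.
$$
Replacing one $m_i$ by the normalized contraction of $T'$ with the other messages never decreases the objective. This iteration may stall below the maximum, and we make no claim of efficient global optimization.

Evaluating \eqref{eq:bath} at one bath requires the smallest eigenvalues of two matrices, of sizes $dD^\Delta$ and $D^2$. For $D=1$ the $B_a$ are real numbers and $g$ cancels. Optimizing over them gives
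$$
-\max_{\|\psi\|=1}\Big\{\langle\psi,h\psi\rangle+\frac\Delta2\sum_a\langle\psi,K_a\psi\rangle^2\Big\},
$$
which is the mean-field energy. Larger baths supply the corrections due to entanglement.

\section{Theoretical Analysis}\label{sec:theory}

All parameters other than $n$ are fixed, $\Delta\ge2$, and $n\to\infty$. We use two standard ensembles.

\begin{assumption}\label{as:uniform}
$G_n$ is uniform among the simple $\Delta$-regular bipartite graphs with sides $V_1,V_2$.
\end{assumption}

\begin{assumption}\label{as:colored}
$\pi$ is uniform among the bijections that preserve the numbers of the legs. Equivalently, $G_\pi$ is a union of $\Delta$ independent uniform perfect matchings.
\end{assumption}

The second ensemble is the appropriate one for tensors that distinguish their legs.

\begin{theorem}{(Free energy)}\label{thm:free}
Under Assumption \ref{as:uniform}, for every Hamiltonian \eqref{eq:model} and every $\beta>0$,
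$$
\frac1{2n}\log Z_{G_n}\longrightarrow\log\lambda(T_\beta)=\max\{\Phi_\beta(m):\ m\mbox{ solves \eqref{eq:cavity}}\}
$$
in probability, and $(2n)^{-1}\log\E Z_{G_n}$ has the same limit. For each $\eta>0$, the free energy falls more than $\eta$ below the limit with probability $e^{-\Omega(n)}$. It exceeds the limit by more than $\eta$ with probability $o(e^{-Cn})$ for every constant $C$.
\end{theorem}

Theorem \ref{thm:free} says that one message, shared by all edges, describes the free energy at every temperature. It also says which solution to take when \eqref{eq:cavity} has several. The main step is the following estimate.

\begin{proposition}{(Moments)}\label{prop:moments}
Let $W\ne0$ have Structure \ref{st:local}. Suppose either that Assumption \ref{as:colored} holds, or that $W$ is symmetric and $\pi$ is uniform among all bijections. Then for each integer $q\ge1$,
$$
\lambda(W)^{2qn}\le\E Z_\pi(W)^q\le\lambda(W)^{2qn}e^{o(n)}.
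$$
\end{proposition}

The two structures give the two inequalities. By Structure \ref{st:global}, $\E Z_\pi(W)$ is the squared norm of a projection of $W^{\otimes n}$, and this gives the lower bound. For the upper bound we insert the edges one at a time. We track a softened maximum of the partial network over p.s.d.\ messages on its free legs. Structure \ref{st:local} turns the partial network into a probability distribution, in which most pairs of free legs are nearly independent. Joining such a pair barely increases the softened maximum.

\begin{theorem}{(Ground energy)}\label{thm:ground}
For every Hamiltonian \eqref{eq:model}, the number $e_*$ in \eqref{eq:bath} is finite, and
$$
\lambda(T_\beta)\le d\,e^{-\beta e_*}\quad(\beta>0),\qquad\lim_{\beta\to\infty}\beta^{-1}\log\lambda(T_\beta)=-e_* .
$$
Under Assumption \ref{as:uniform}, $E_0(H_{G_n})/(2n)\to e_*$ in probability.
\end{theorem}

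A general message may depend on imaginary time and need not come from any Hamiltonian. Theorem \ref{thm:ground} shows that at zero temperature nothing is lost by using static Hermitian baths. The proof writes a message as a continuous matrix product state \citep{verstraete2010}. It then changes to a balanced gauge, a continuous version of the canonical form of \citet{vidal2003}, in which each instant defines a bath.

\begin{theorem}{(Tensor network states)}\label{thm:peps}
Under Assumption \ref{as:colored}, for every injective $A$,
$$
\frac1{2n}\log\|\Psi_\pi\|^2\longrightarrow\log\lambda(A^\dagger A)
$$
in probability. The limit is the largest Bethe value among the solutions of \eqref{eq:bp}.
\end{theorem}

Local observables follow by differentiation. For a Hermitian $d\times d$ matrix $O$, let
$$
O_n=\frac1{2n}\Big(\sum_{u\in V_1}O^{(u)}+\sum_{v\in V_2}\bar O^{(v)}\Big).
$$
In Theorem \ref{thm:free}, let $W_s$ be the path tensor with $h$ replaced by $h+sO/\beta$. In Theorem \ref{thm:peps}, let $W_s=A^\dagger e^{sO}A$.

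\begin{corollary}{(Local observables)}\label{cor:obs}
In both settings $\varphi(s)=\log\lambda(W_s)$ is convex, and so is differentiable outside a countable set. Suppose it is differentiable at $0$. Then the expectation of $O_n$ in the Gibbs state, or in the normalized PEPS, converges in probability to its cavity value
$$
\frac{d}{ds}\Big|_{s=0}\log|\langle m_1\otimes\cdots\otimes m_\Delta,W_s\rangle| ,
$$
where $(m_1,\ldots,m_\Delta)$ is any maximizer in \eqref{eq:lambda} for $W_0$.
\end{corollary}

\section{Application to the Heisenberg Antiferromagnet}\label{sec:app}

Let $S=(S_x,S_y,S_z)$ be the spin-$1/2$ matrices, and consider $\sum_{uv}S^{(u)}\cdot S^{(v)}$ on a random cubic bipartite graph. A rotation by the angle $\pi$ about the $y$ axis sends $S$ to $-\bar S$. Applying it on $V_2$ gives \eqref{eq:model} with $h=0$ and $K=S$. By Theorem \ref{thm:ground}, the ground energy per site converges to $e_*$.

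Baths of size one give the N\'eel energy $-3/8$. Now take the bath of size two
$$
g={\rm diag}(0,-1),\qquad B_x=S_x,\qquad B_y=S_y,\qquad B_z={\rm diag}(2/5,-1/2).
$$
Note that $S_x\otimes\bar S_x+S_y\otimes\bar S_y=(|00\rangle\langle11|+|11\rangle\langle00|)/2$. Compress $-H_{\rm star}$ to the span of $|0\rangle|000\rangle$ and $|1\rangle(|100\rangle+|010\rangle+|001\rangle)/\sqrt3$, and restrict $-H_{\rm pair}$ to the invariant span of $|00\rangle$ and $|11\rangle$. The resulting matrices are
$$
\begin{pmatrix}3/5&\sqrt3/2\\ \sqrt3/2&-23/20\end{pmatrix}
\qquad\mbox{and}\qquad
\begin{pmatrix}4/25&1/2\\ 1/2&-7/4\end{pmatrix}.
$$
The other two eigenvalues of $-H_{\rm pair}$ equal $-6/5$. Hence
$$
e_*\le-\frac{5\sqrt{97}-11}{40}+\frac32\cdot\frac{\sqrt{46481}-159}{200}<-0.5316 .
$$
The Hamiltonian is also a sum of $n$ stars of ground energy $-5/4$, so $e_*\ge-5/8$. A two-level bath thus closes more than $60\%$ of the gap between the N\'eel energy and this lower bound. Optimizing over larger baths converges to the exact value.

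\section{Discussion}\label{sec:disc}

Our results are confined to bipartite graphs and to couplings of the form \eqref{eq:model}. They do not cover the Heisenberg ferromagnet, the antiferromagnet in a uniform field, or frustrated and disordered systems, for which a single message is not expected to suffice in general. The classical theorem of \citet{galanis2015} allows every nonnegative symmetric interaction matrix, and it would be interesting to know whether that generality has a quantum counterpart. A second question is whether static baths already approach the maximum in Theorem \ref{thm:free} at finite $\beta$. We prove only that they give the lower bounds \eqref{eq:bathbound}. Finally, a bound on the size of bath needed for a given accuracy in \eqref{eq:bath} would turn Theorem \ref{thm:ground} into an algorithm with a guaranteed running time.

\section*{Appendix}
\subsection*{A: Proofs}

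\subsubsection*{Preliminaries}

We use four standard facts.
\begin{enumerate}
\item[(F1)] If $W\in\cH^{\otimes\Delta}$ is symmetric, the supremum in \eqref{eq:lambda} is unchanged by requiring $m_1=\cdots=m_\Delta$ \citep{banach1938}.
\item[(F2)] Let $\pi$ be uniform among all bijections. The probability that $G_\pi$ is simple tends to a positive constant, and given this event $G_\pi$ has the law in Assumption \ref{as:uniform} \citep{bekessy1972}.
\item[(F3)] Let $\pi$ have either law in Proposition \ref{prop:moments}. Suppose a function $f(\pi)$ changes by at most $c$ when two legs of $V_1$ exchange partners. Then $\PP(|f-\E f|\ge t)\le2\exp\{-t^2/(2\Delta nc^2)\}$. This is Azuma's inequality for the martingale that reveals the partners one at a time; see \citet{wormald1999}.
\item[(F4)] For continuous $f$ on $[0,\beta]\times\{1,\ldots,r\}$, consider the function $\omega\mapsto\prod_jf(t_j,a_j)$. These functions span a dense subspace of $L^2(\Omega_\beta)$. They are the exponential vectors of the symmetric Fock space \citep[Section 19]{partha1992}.
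\end{enumerate}

\begin{lemma}\label{lem:max}
Let $W\ne0$ have Structure \ref{st:local}. The supremum in \eqref{eq:lambda} is attained at p.s.d.\ messages, which can be taken equal if $W$ is symmetric. At such a maximizer, the contraction of $W$ with all messages but the $i$th equals $\lambda(W)m_i$.
\end{lemma}

\begin{proof}
The tensor $W$ is a norm limit of finite sums of product tensors. So the objective is weakly continuous on the product of the unit balls, and the supremum is attained. By (F1) it is attained at equal messages when $W$ is symmetric.

Let $X=m_1\otimes\cdots\otimes m_\Delta$ be a maximizer. The polar decomposition gives $|\langle\psi,X\psi\rangle|^2\le\langle\psi,|X|\psi\rangle\langle\psi,|X^\dagger|\psi\rangle$ for every $\psi$. Writing $W=\sum_l\psi_l\psi_l^\dagger$ and using Cauchy--Schwarz,
$$
\lambda(W)^2=|\tr(WX)|^2\le\tr(W|X|)\tr(W|X^\dagger|).
$$
Both $|X|=\bigotimes_i|m_i|$ and $|X^\dagger|$ are products of unit messages, so each factor on the right is at most $\lambda(W)$. Hence $(|m_1|,\ldots,|m_\Delta|)$ is a maximizer. If $y_i$ denotes the contraction in the statement, then $\|y_i\|\le\lambda(W)=\langle m_i,y_i\rangle$, which forces $y_i=\lambda(W)m_i$.
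\end{proof}

\subsubsection*{Proof of Proposition \ref{prop:moments}}

\begin{proof}
Write $\lambda=\lambda(W)$. In both ensembles $P_\pi$ is uniform on a finite group of unitaries. So $\Pi=\E P_\pi$ is the orthogonal projection onto the invariant vectors, and
\begin{align}
\E Z_\pi(W)=\|\Pi W^{\otimes n}\|^2.\label{eq:proj}
\end{align}
The vector $(m_1\otimes\cdots\otimes m_\Delta)^{\otimes n}$ given by Lemma \ref{lem:max} is invariant. Hence $\E Z_\pi(W)\ge\lambda^{2n}$. Also $Z_\pi(W)\ge0$, because it is the trace of a product of two p.s.d.\ operators. Jensen's inequality gives the lower bound for all $q$.

Let $W^{[q]}\in(\cH^{\otimes q})^{\otimes\Delta}$ be the product of $q$ copies of $W$ with corresponding legs grouped together. Then $Z_\pi(W)^q=Z_\pi(W^{[q]})$, and \eqref{eq:proj} holds for $W^{[q]}$ as well. A larger group has a smaller projection. It therefore suffices to prove the upper bound under Assumption \ref{as:colored}. In Steps 1--4 we suppose that $\cK$ is finite-dimensional, and we put $N=\Delta n$.

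\medskip\noindent\textit{Step 1: partial networks.}
Let $P$ be a partial matching between the legs of $V_1$ and $V_2$, and assign a Hermitian matrix $X_i$ to each free leg $i$. Take one copy of $\cK$ for every matched pair and one for every free leg. On their tensor product, let $M_1$ consist of a copy of $W$ on the legs of each vertex of $V_1$, and of $X_j$ on each free leg $j$ of $V_2$. Define $M_2$ in the same way with the sides exchanged, and set $f_P(X)=\tr(M_1M_2)$. This real multilinear form has three properties.
\begin{enumerate}
\item[(a)] $f_P(X)\ge0$ if all $X_i$ are p.s.d.
\item[(b)] $|f_\emptyset(X)|\le\lambda^{2n}\prod_i\|X_i\|$, and $f_\pi=Z_\pi(W)$ for a complete matching $\pi$.
\item[(c)] Let $i,j$ be free legs on opposite sides, and let $(C_\nu)$ be an orthonormal basis of the Hermitian matrices. Then $f_{P+ij}$ is obtained from $f_P$ by putting $X_i=X_j=C_\nu$ and summing over $\nu$.
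\end{enumerate}

Fix $\epsilon\in(0,1)$ and an even integer $p\ge2$. By compactness we can choose p.s.d.\ matrices $Y_1,\ldots,Y_\sigma$ of unit norm that span the Hermitian matrices and satisfy
\begin{align}
\|x\|\le(1+\epsilon)\max_{1\le b\le\sigma}\langle x,Y_b\rangle\qquad\mbox{for every p.s.d. }x.\label{eq:net}
\end{align}
Put $Y_0=\sigma^{-1}\sum_{b=1}^\sigma Y_b$. For an assignment $\theta$ of labels in $\{0,\ldots,\sigma\}$ to the free legs, write $f_P(\theta)=f_P((Y_{\theta_i})_i)$, and let $J(\theta)$ be the number of nonzero labels. Define
$$
F_s(P)=\sum_\theta e^{sJ(\theta)}f_P(\theta)^p,\qquad \Gamma(P)=\exp\Big\{\frac1p\int_0^1\log F_s(P)\,ds\Big\}.
$$
If $F_s(P)=0$ for some $s$, then $f_P$ and all its extensions vanish identically, and we set $\Gamma(P)=0$. By (b),
\begin{align}
\Gamma(\emptyset)\le(1+e\sigma)^{2N/p}\lambda^{2n},\qquad\Gamma(\pi)=Z_\pi(W).\label{eq:ends}
\end{align}

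\medskip\noindent\textit{Step 2: most pairs of legs are nearly independent.}
This step is a variant of the pinning argument of \citet{montanari2008} and \citet{coja2018}; a related conditioning is used for quantum states by \citet{brandao2016}. Fix $P$ with $\Gamma(P)>0$, and fix $s\in[0,1]$. For $b\in\{1,\ldots,\sigma\}$, let $w(0,b)=1/\sigma$, and let $w(b',b)=1\{b'=b\}$ for $b'\ge1$. Introduce $p$ further assignments $\xi^1,\ldots,\xi^p$ with labels in $\{1,\ldots,\sigma\}$. Give $(\theta,\xi^1,\ldots,\xi^p)$ a probability proportional to
$$
e^{sJ(\theta)}\prod_{l=1}^p\Big\{f_P(\xi^l)\prod_iw(\theta_i,\xi^l_i)\Big\},
$$
which is nonnegative by (a). We write $\E_s$ and $\Var_s$ for this law. By multilinearity, $\theta$ has law $e^{sJ(\theta)}f_P(\theta)^p/F_s(P)$. Given $\theta$, the $\xi^l$ are independent with a common law $\mu_\theta$.

Let $Q$ be the number of free legs $i$ with $\xi_i^1=\cdots=\xi_i^p$. Given the $\xi^l$, the label $\theta_i$ is nonzero with probability $e^s/(e^s+\sigma^{-p})\ge1/2$ at such a leg, and it is zero at every other leg. So the conditional mean of $J$ is $Q$ times a constant that is at least $1/2$, and $\Var_sQ\le4\Var_sJ$. Moreover $\Var_sJ=\frac{d}{ds}\E_sJ$ and $0\le J\le2N$. Therefore
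\begin{align}
\int_0^1\Var_sQ\,ds\le8N.\label{eq:varQ}
\end{align}

Under $\mu_\theta$, let $u_{ib}$ be the mean of $1\{\xi_i=b\}$, and let $(c_{ib,jb'})$ be the covariance matrix of these indicators. Since $Q=\sum_{i,b}\prod_l1\{\xi^l_i=b\}$,
\begin{align*}
\Var_s(Q\mid\theta)&=\sum_{i,b,j,b'}\big\{(c_{ib,jb'}+u_{ib}u_{jb'})^p-(u_{ib}u_{jb'})^p\big\}\\
&=\sum_{l=1}^p\binom pl\sum_{i,b,j,b'}u_{ib}^{p-l}\,c_{ib,jb'}^{\,l}\,u_{jb'}^{p-l}.
\end{align*}
Each inner sum is nonnegative, because entrywise powers of a p.s.d.\ matrix are p.s.d. Keeping only $l=p$, and recalling that $p$ is even, we obtain
$$
\Var_s(Q\mid\theta)\ge\sum_{i,j}c_{ij}(\theta)^p,\qquad c_{ij}(\theta)=\max_{b,b'}|c_{ib,jb'}|\le1 .
$$
Put $\delta_{ij}(s)=\{\E_sc_{ij}(\theta)^p\}^{1/p}$ and $\bar\delta_{ij}=\int_0^1\delta_{ij}(s)\,ds\in[0,1]$. By the law of total variance, \eqref{eq:varQ} and Jensen's inequality,
\begin{align}
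\sum_{i,j}\bar\delta_{ij}^{\,p}\le8N.\label{eq:delta}
\end{align}

\medskip\noindent\textit{Step 3: joining one pair.}
Write $\sum_\nu C_\nu\otimes C_\nu=\sum_{b,b'\ge1}\gamma_{bb'}Y_b\otimes Y_{b'}$, and put $\gamma=\sigma^2(4+\sum|\gamma_{bb'}|)$. We claim that for free legs $i,j$ on opposite sides,
\begin{align}
\Gamma(P+ij)\le(1+\epsilon)^2e^{\gamma\bar\delta_{ij}}\,\Gamma(P).\label{eq:step}
\end{align}
Fix labels $\theta'$ on the other free legs, and let $\cA$ be the resulting bilinear form in $(X_i,X_j)$. Let $\theta^0$ extend $\theta'$ by $\theta_i=\theta_j=0$, and put $z=\cA(Y_0,Y_0)=f_P(\theta^0)$. If $z=0$, then $\cA=0$ by (a), since the $Y_b$ span. Such $\theta'$ contribute nothing to $F_s(P+ij)$, so suppose $z>0$.

Define Hermitian matrices $x,y$ by $\cA(\cdot,Y_0)=\langle x,\cdot\rangle$ and $\cA(Y_0,\cdot)=\langle y,\cdot\rangle$. They are p.s.d.\ by (a). Under $\mu_{\theta^0}$, the event $\{\xi_i=b,\xi_j=b'\}$ has probability $\cA(Y_b,Y_{b'})/(\sigma^2z)$. Hence the form $\cR=\cA-z^{-1}\langle x,\cdot\rangle\langle y,\cdot\rangle$ satisfies
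$$
\cR(Y_b,Y_{b'})=\sigma^2z\,c_{ib,jb'}\qquad(b,b'\ge1),
$$
with the covariances taken at $\theta^0$. By (c),
$$
f_{P+ij}(\theta')=\frac{\langle x,y\rangle}{z}+\sum_{b,b'\ge1}\gamma_{bb'}\cR(Y_b,Y_{b'}).
$$
By Cauchy--Schwarz and \eqref{eq:net}, there are $b,b'\ge1$ with
$$
\frac{\langle x,y\rangle}{z}\le(1+\epsilon)^2\frac{\langle x,Y_b\rangle\langle y,Y_{b'}\rangle}{z}=(1+\epsilon)^2\{\cA(Y_b,Y_{b'})-\cR(Y_b,Y_{b'})\}.
$$
Together these give
$$
0\le f_{P+ij}(\theta')\le(1+\epsilon)^2\max_{b,b'\ge1}\cA(Y_b,Y_{b'})+\gamma f_P(\theta^0)\,c_{ij}(\theta^0).
$$
Take $\ell_p$ norms over $\theta'$ with weights $e^{sJ(\theta')}$. The maximum has norm at most $F_s(P)^{1/p}$, because $s\ge0$. The product $f_P(\theta^0)c_{ij}(\theta^0)$ has norm at most $F_s(P)^{1/p}\delta_{ij}(s)$. Minkowski's inequality gives
$$
F_s(P+ij)^{1/p}\le\{(1+\epsilon)^2+\gamma\delta_{ij}(s)\}F_s(P)^{1/p}.
$$
Taking logarithms and integrating over $s$ proves \eqref{eq:step}.

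\medskip\noindent\textit{Step 4: building the graph.}
Generate the $\Delta$ matchings in turn. When the current matching has $k$ free legs on each side, join a uniform one of the $k^2$ available pairs. This produces the law in Assumption \ref{as:colored}. By \eqref{eq:delta}, the mean of $\bar\delta_{ij}$ over the available pairs is at most $\eta_k=\min\{1,(8N/k^2)^{1/p}\}$. Since $e^{q\gamma t}\le1+e^{q\gamma}t$ for $t\in[0,1]$, \eqref{eq:step} yields
$$
\E\{\Gamma(P+ij)^q\mid P\}\le(1+\epsilon)^{2q}\exp(e^{q\gamma}\eta_k)\,\Gamma(P)^q.
$$
We have $\sum_{k\le n}\eta_k=o(n)$, because $\eta_k\to0$ uniformly for $k\ge n^{2/3}$. Iterating and using \eqref{eq:ends},
$$
\limsup_{n\to\infty}\frac1{2qn}\log\E Z_\pi(W)^q\le\log\lambda+\Delta\log(1+\epsilon)+\frac\Delta p\log(1+e\sigma).
$$
The number $\sigma$ does not depend on $p$. Letting $p\to\infty$ and then $\epsilon\to0$ proves the upper bound in finite dimension.

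\medskip\noindent\textit{Step 5: infinite dimension.}
For any tensor $X$ with $\Delta$ legs, let $\rho(X)=\limsup_n\|\Pi_nX^{\otimes n}\|^{1/n}\le\|X\|$, where $\Pi_n$ is the projection for Assumption \ref{as:colored}. The projection $\Pi_n$ absorbs permutations of the $n$ tensors, and $\Pi_n=\Pi_n(\Pi_k\otimes I)$ for $k\le n$. Hence
$$
\|\Pi_n(X+X')^{\otimes n}\|\le\sum_{k=0}^n\binom nk\|\Pi_kX^{\otimes k}\|\,\|X'\|^{n-k}.
$$
For each $\eta>0$ there is a constant $C$ with $\|\Pi_kX^{\otimes k}\|\le C(\rho(X)+\eta)^k$ for all $k$. It follows that $\rho(X+X')\le\rho(X)+\|X'\|$.

Let $W_D$ be the compression of $W$ to the span of the first $D$ basis vectors of $\cK$ on every leg. It is p.s.d., $\lambda(W_D)\le\lambda$, and $\|W-W_D\|\to0$. By Step 4 and \eqref{eq:proj}, $\rho(W_D^{[q]})\le\lambda^q$. Thus
$$
\rho(W^{[q]})\le\lambda^q+\|W^{[q]}-W_D^{[q]}\|\longrightarrow\lambda^q .
$$
By \eqref{eq:proj}, this is the required upper bound.
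\end{proof}

\subsubsection*{Proof of Theorem \ref{thm:free}}

\begin{proof}
Let $\lambda=\lambda(T_\beta)$. Every nonzero $m$ has $\Phi_\beta(m)\le\log\lambda$, and Lemma \ref{lem:max} gives a solution of \eqref{eq:cavity} with equality. This proves the identity between the two expressions for the limit.

Let $\pi$ be uniform among all bijections, and put $Z=Z_\pi(T_\beta)=Z_{G_\pi}>0$. Exchanging two partners changes $H_{G_\pi}$ by at most $4r\kappa^2$ in operator norm. It therefore changes $\log Z$ by at most $4\beta r\kappa^2$, and (F3) applies. By the Paley--Zygmund inequality and Proposition \ref{prop:moments},
$$
\PP(Z\ge\lambda^{2n}/2)\ge\PP(Z\ge\E Z/2)\ge\frac{(\E Z)^2}{4\,\E Z^2}\ge e^{-o(n)}.
$$
If $\E\log Z\le2n(\log\lambda-\eta)$ along a subsequence for some $\eta>0$, then (F3) would make the left side exponentially small. On the other hand, $\E\log Z\le\log\E Z\le2n\log\lambda+o(n)$. Hence $(2n)^{-1}\E\log Z\to\log\lambda$, and by (F3) a deviation of size $\eta$ has probability $e^{-\Omega(n)}$. For every integer $q\ge1$, Markov's inequality also gives
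$$
\PP\{Z\ge\lambda^{2n}e^{2\eta n}\}\le e^{-2q\eta n+o(n)}.
$$

By (F2), conditioning on simplicity multiplies these probabilities, and $\E Z$, by at most a constant. This proves the tail bounds for $G_n$ and the upper bound on $\E Z_{G_n}$. The lower bound on $\E Z_{G_n}$ follows from the convergence in probability.
\end{proof}

\subsubsection*{Proof of Theorem \ref{thm:ground}}

\begin{proof}
\textit{Step 1: every bath gives a message.}
For a bath $\sB$ of size $D$, let $m_\sB(\omega)$ be $\tr U_\beta(\omega)$ with $(h,K_a)$ replaced by $(g,B_a)$. The Dyson expansion gives
$$
\langle m_\sB^{\otimes\Delta},T_\beta\rangle=\tr e^{-\beta H_{\rm star}},\qquad\|m_\sB\|^2=\tr e^{-\beta H_{\rm pair}}.
$$
Consequently
\begin{align}
\log\lambda(T_\beta)\ge\log\tr e^{-\beta H_{\rm star}}-\frac\Delta2\log\tr e^{-\beta H_{\rm pair}}\ge-\beta\cE(\sB)-\Delta\log D.\label{eq:bathbound}
\end{align}
Divide by $\beta$ and let $\beta\to\infty$. By \eqref{eq:Tnorm}, $\cE(\sB)\ge-\|h\|_{\rm op}-\Delta r\kappa^2/2$, so $e_*$ is finite. We also obtain $\liminf_\beta\beta^{-1}\log\lambda(T_\beta)\ge-e_*$.

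It remains to prove $\lambda(T_\beta)\le de^{-\beta e_*}$. By (F1) and (F4), it is enough to show
\begin{align}
|\langle m^{\otimes\Delta},T_\beta\rangle|\le d\,e^{-\beta e_*}\|m\|^\Delta\label{eq:target}
\end{align}
when $m$ is a finite linear combination of exponential vectors. Such a message has the form
$$
m(\omega)=x^\dagger F_{a_1}(t_1)\cdots F_{a_k}(t_k)\,y,
$$
where $x,y\in\C^D$ and the $F_a(t)$ are continuous diagonal matrices.

\medskip\noindent\textit{Step 2: the balanced gauge.}
Fix $\epsilon>0$, and solve on $[0,\beta]$ the linear equations
$$
L'=\sum_aF_a^\dagger LF_a,\quad L(0)=xx^\dagger+\epsilon I,\qquad R'=-\sum_aF_aRF_a^\dagger,\quad R(\beta)=yy^\dagger+\epsilon I.
$$
Their Dyson series show that $L(t)$ and $R(t)$ are positive definite. Differentiation shows that $\nu_\epsilon=\tr\{L(t)R(t)\}$ does not depend on $t$. Evaluating at $t=\beta$ shows that $\nu_\epsilon\to\|m\|^2$ as $\epsilon\to0$.

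Let $S(t)$ be the positive square root of $L^{-1/2}(L^{1/2}RL^{1/2})^{1/2}L^{-1/2}$. It is continuously differentiable and satisfies $S^2LS^2=R$. Define
$$
\Lambda=SLS=S^{-1}RS^{-1},\qquad G=S^{-1}S',\qquad N_a=S^{-1}F_aS.
$$
Then $\Lambda(t)$ is positive definite and $\|\Lambda(t)\|^2=\nu_\epsilon$. Differentiating the two expressions for $\Lambda$ gives
\begin{align}
\Lambda'=G^\dagger\Lambda+\Lambda G+\sum_aN_a^\dagger\Lambda N_a=-G\Lambda-\Lambda G^\dagger-\sum_aN_a\Lambda N_a^\dagger .\label{eq:two}
\end{align}
Write $g=(G+G^\dagger)/2$ and $N_a=B_a+{\rm i}\widetilde B_a$, with $B_a$ and $\widetilde B_a$ Hermitian. For each $t$ this defines a bath $\sB_t=(g(t),B_1(t),\ldots,B_r(t))$. Under the identification of $\C^D\otimes\C^D$ with matrices, $-H_{\rm pair}(\sB_t)$ is the self-adjoint map
$$
\mathcal L(X)=gX+Xg+\sum_aB_aXB_a .
$$
We have $N_a^\dagger\Lambda N_a+N_a\Lambda N_a^\dagger=2B_a\Lambda B_a+2\widetilde B_a\Lambda\widetilde B_a$. So the second equality in \eqref{eq:two} says that
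$$
\mathcal L(\Lambda)=-\sum_a\widetilde B_a\Lambda\widetilde B_a\preceq0 .
$$
By the Trotter formula, $e^{s\mathcal L}$ preserves the p.s.d.\ cone for $s\ge0$. Hence $\frac{d}{ds}e^{s\mathcal L}(\Lambda)\preceq0$, and $0\preceq e^{s\mathcal L}(\Lambda)\preceq\Lambda$. Every Hermitian matrix lies between two multiples of $\Lambda$, so the semigroup is bounded and $\mathcal L$ has no positive eigenvalue. Thus $E_0(H_{\rm pair}(\sB_t))\ge0$. The definition of $e_*$ now gives
\begin{align}
E_0(H_{\rm star}(\sB_t))\ge e_*\qquad(0\le t\le\beta).\label{eq:starbound}
\end{align}

\medskip\noindent\textit{Step 3: bounding the star.}
Put $\tilde x=S(0)x$ and $\tilde y=S(\beta)^{-1}y$. The matrix $\mathcal U(s,t)=S(s)^{-1}S(t)$ solves $\partial_t\,\mathcal U=\mathcal UG(t)$, and
$$
m(\omega)=\tilde x^\dagger\,\mathcal U(0,t_1)N_{a_1}(t_1)\,\mathcal U(t_1,t_2)\cdots N_{a_k}(t_k)\,\mathcal U(t_k,\beta)\,\tilde y .
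$$
On $\C^d\otimes(\C^D)^{\otimes\Delta}$, let $\mathcal W$ solve $\mathcal W'=\mathcal W\mathcal G(t)$ with $\mathcal W(0)=I$, where
$$
\mathcal G(t)=h^{(0)}+\sum_{i=1}^\Delta\Big(\bar G(t)^{(i)}+\sum_aK_a^{(0)}\bar N_a(t)^{(i)}\Big).
$$
Expanding $\mathcal W(\beta)$ in the coupling terms shows that
$$
\langle m^{\otimes\Delta},T_\beta\rangle=\sum_{k=1}^d\Big\langle|k\rangle\otimes\bar{\tilde x}^{\otimes\Delta},\ \mathcal W(\beta)\big(|k\rangle\otimes\bar{\tilde y}^{\otimes\Delta}\big)\Big\rangle .
$$
The Hermitian part of $\mathcal G(t)$ is $-H_{\rm star}(\sB_t)$. By \eqref{eq:starbound}, $(\mathcal W\mathcal W^\dagger)'\preceq-2e_*\mathcal W\mathcal W^\dagger$, and so $\|\mathcal W(\beta)\|_{\rm op}\le e^{-\beta e_*}$. Also $\tilde x\tilde x^\dagger\preceq\Lambda(0)$ and $\tilde y\tilde y^\dagger\preceq\Lambda(\beta)$, so $\|\tilde x\|^2$ and $\|\tilde y\|^2$ are at most $\nu_\epsilon^{1/2}$. Therefore
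$$
|\langle m^{\otimes\Delta},T_\beta\rangle|\le d\,e^{-\beta e_*}\nu_\epsilon^{\Delta/2}.
$$
Letting $\epsilon\to0$ proves \eqref{eq:target}. With Step 1, this gives $\beta^{-1}\log\lambda(T_\beta)\to-e_*$.

Finally, $e^{-\beta E_0(H_G)}\le Z_G\le d^{2n}e^{-\beta E_0(H_G)}$, so
$$
\Big|\frac{E_0(H_{G_n})}{2n}+\frac{\log Z_{G_n}}{2n\beta}\Big|\le\frac{\log d}{\beta}.
$$
Apply Theorem \ref{thm:free} for fixed $\beta$, and then let $\beta\to\infty$.
\end{proof}

\subsubsection*{Proof of Theorem \ref{thm:peps}}

\begin{proof}
Let $W=A^\dagger A$. By injectivity, $c_1I\preceq W\preceq c_2I$ with $0<c_1\le1\le c_2$. Suppose two legs of $V_1$ exchange partners. In $Z_\pi(W)=\tr(M_1M_2)$, replace $W$ by $I$ at the one or two vertices that own these legs, and call the result $Z^0$. All the operators involved are positive definite, so $0<c_1^2Z^0\le Z_\pi(W)\le c_2^2Z^0$. The exchange does not affect $Z^0$. Hence it changes $\log Z_\pi(W)$ by at most $2\log(c_2/c_1)$.

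Proposition \ref{prop:moments}, the Paley--Zygmund inequality and (F3) now give the convergence exactly as in the proof of Theorem \ref{thm:free}. Every Bethe value is at most $\log\lambda(W)$, and Lemma \ref{lem:max} provides a solution of \eqref{eq:bp} that attains it.
\end{proof}

\subsubsection*{Proof of Corollary \ref{cor:obs}}

\begin{proof}
Let $\varphi_n(s)$ be $(2n)^{-1}\log\tr e^{-\beta H_{G_n}+2nsO_n}$ in the first setting, and $(2n)^{-1}\log\langle\Psi_\pi,e^{2nsO_n}\Psi_\pi\rangle$ in the second. In both cases $\varphi_n$ is convex, and $\varphi_n'(0)$ is the expectation of $O_n$. Apply Theorem \ref{thm:free} to $h+sO/\beta$, or Theorem \ref{thm:peps} to $e^{sO/2}A$. This gives $\varphi_n(s)\to\varphi(s)$ in probability for each $s$, so $\varphi$ is convex. Bounding $\varphi_n'(0)$ between difference quotients shows that $\varphi_n'(0)\to\varphi'(0)$ in probability whenever $\varphi'(0)$ exists.

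The function $s\mapsto\log|\langle m_1\otimes\cdots\otimes m_\Delta,W_s\rangle|$ is differentiable near $0$. It lies below $\varphi$ and equals $\varphi$ at $0$, so the two derivatives at $0$ agree.
\end{proof}

\end{document}
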